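\documentclass[number,3p]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Almost everywhere convergence of Fourier and Fourier-Dunkl series\\ with values in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier series of all $L^p$ functions with values in a Banach space $X$ converge in mean exactly when $X$ is a UMD space. We prove that they then converge almost everywhere, which answers a question of Rubio de Francia. More generally, the polynomial Carleson operator is bounded on $L^p(w;X)$ for every UMD space $X$, every $1<p<\infty$ and every $A_p$ weight $w$. We deduce weighted maximal inequalities for $X$-valued Fourier-Dunkl series of any order, and show that the UMD property is necessary.
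\end{abstract}

\maketitle

\section{Introduction}

Fix $\alpha>-1$, put $\kappa=\alpha+\frac12$, and let $s_1<s_2<\cdots$ be the positive zeros of the Bessel function $J_{\alpha+1}$ (the facts on Bessel functions used below are in~\cite{Wat}). For real $t\neq0$ write
\[
 u(t)=|t|^{1/2}J_\alpha(|t|),\qquad
 v(t)=\operatorname{sgn}(t)\,|t|^{1/2}J_{\alpha+1}(|t|),\qquad W=u+iv.
\]
Up to a constant, $|t|^{-\kappa}W(t)$ is the Dunkl kernel $E_\alpha(it)$. Let $c_\alpha=2^{\alpha+1}\Gamma(\alpha+1)$ and $d\mu_\alpha=c_\alpha^{-1}|x|^{2\alpha+1}\,dx$ on $(-1,1)$. By~\cite{CV}, the functions
\[
 e_0=\big((\alpha+1)c_\alpha\big)^{1/2},\qquad
 e_{\pm j}(x)=\Big(\frac{c_\alpha}{2s_j}\Big)^{1/2}
 \frac{|x|^{-\kappa}\,W(\pm s_jx)}{|J_\alpha(s_j)|},\quad j\ge1,
\]
form an orthonormal basis of $L^2(d\mu_\alpha)$. The partial sums of the Fourier-Dunkl series are
\[
 S_nf=\sum_{|j|\le n}e_j\int_{-1}^1f\,\overline{e_j}\,d\mu_\alpha .
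\]
When $\alpha=-1/2$, $e_j(x)$ is a constant multiple of $e^{i\pi jx}$ and this is the ordinary Fourier series.

Ciaurri, P\'erez, Reyes and Varona~\cite{CPRV} studied the weighted mean convergence of $S_nf$ by reducing it to the Hilbert transform and to operators of Hardy type. An argument of this kind still works when $f$ takes values in a Banach space $X$, provided the Hilbert transform is bounded on $L^p(\R;X)$. By theorems of Burkholder and Bourgain, this happens if and only if $X$ is a UMD space, that is, $X$-valued martingale differences are unconditional; see~\cite{Bou83,HNVW}.

Almost everywhere convergence lies deeper. For scalar Fourier series it is the theorem of Carleson and Hunt~\cite{Car,Hunt}, extended to $A_p$ weights by Hunt and Young~\cite{HY}. Bessel and Dunkl versions can be found in~\cite{GPRV,Slo}. Rubio de Francia~\cite{RdF85,RdF86} proved it for UMD lattices and asked whether it holds in every UMD space. In other words, \emph{does mean convergence by itself force almost everywhere convergence?}

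For general UMD spaces, Parcet, Soria and Xu~\cite{PSX} obtained $\|S_nf(x)\|=o(\log\log n)$ almost everywhere. Hyt\"onen and Lacey~\cite{HL} proved convergence when $X$ is a complex interpolation space between a Hilbert space and a UMD space. Later work, such as~\cite{AU}, keeps a hypothesis of this kind, which serves to import the orthogonality of wave packets from the Hilbert space. As far as we know, the general case has remained open.

The purpose of this paper is to answer the question affirmatively. The proof also covers polynomial modulations, for which the scalar theorem is due to Lie~\cite{Lie} (see also~\cite{ZK}). It uses no interpolation with a Hilbert space and does not rely on the scalar theorems.

We now fix some notation. Banach spaces are complex, and $p'=p/(p-1)$. We write $|I|$ for the length of an interval, $\av g_I$ for the mean of $g$ over $I$, and $\cM$ for the Hardy-Littlewood maximal operator. A weight $w$ on $\R$ belongs to $A_p$ if
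\[
 \sup_I\,\av w_I\,\av{w^{1-p'}}_I^{\,p-1}<\infty .
\]
Given $\delta\in\N$, let $\cP$ be the space of real polynomials of degree at most $\delta$. The polynomial Carleson operator is
\[
 \cC f(x)=\sup_{P\in\cP}\,\sup_{\varepsilon>0}
 \Big\|\int_{|x-y|>\varepsilon}\frac{e^{iP(y)}f(y)}{x-y}\,dy\Big\| .
\]
The letters $C$ and $c$ stand for positive constants that may change from line to line. They may depend on the fixed data: the space, the degree, the exponents, the weight and $\alpha$.

\section{Main results}

Our principal result is the following.

\begin{theorem}\label{t1}
Let $X$ be a UMD space, $\delta\in\N$, $1<p<\infty$ and $w\in A_p$. Then
\[
 \|\cC f\|_{L^p(w)}\le C\|f\|_{L^p(w;X)}\qquad\text{for all } f\in L^p(w;X).
\]
\end{theorem}

To state its consequence for Fourier-Dunkl series, put $\theta=\max\{-\kappa,0\}$, so that $0\le\theta<1/2$.

\begin{theorem}\label{t2}
Let $X$ be a UMD space, $\alpha>-1$ and $1<p<\infty$. Let $U$ be a weight on $(-1,1)$ and $w(x)=U(x)^p|x|^{\kappa(2-p)}$. Assume that the $2$-periodic extensions of
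\begin{equation}\label{cond}
 w(x)|x|^{\theta p}\qquad\text{and}\qquad w(x)|x|^{-\theta p}
\end{equation}
belong to $A_p$. Then, for every $f\in L^p(U^pd\mu_\alpha;X)$,
\[
 \Big\|\sup_n\|S_nf\|\Big\|_{L^p(U^pd\mu_\alpha)}\le C\|f\|_{L^p(U^pd\mu_\alpha;X)},
\]
and $S_nf\to f$ both almost everywhere and in norm.
\end{theorem}

For $\alpha\ge-1/2$ the two weights in~\eqref{cond} coincide. For even $U$, the hypothesis is exactly the one-weight condition for mean convergence in~\cite[Theorems 1 and 2]{CPRV}. The assumption on $X$ cannot be relaxed:

\begin{theorem}\label{t3}
Let $X$ be a Banach space. If, for some $\alpha>-1$ and $1<p<\infty$, the operators $S_n$ are uniformly bounded on $L^p(d\mu_\alpha;X)$, then $X$ is a UMD space.
\end{theorem}

Taking $U=1$ and using the Banach-Steinhaus theorem, we obtain a characterization.

\begin{corollary}
Let $1<p<\infty$ and $\alpha>-1$. If $\alpha>-1/2$, assume also that
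$\frac{4(\alpha+1)}{2\alpha+3}<p<\frac{4(\alpha+1)}{2\alpha+1}$.
For a Banach space $X$, the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is a UMD space;
\item[(b)] $S_nf\to f$ in norm for every $f\in L^p(d\mu_\alpha;X)$;
\item[(c)] $f\mapsto\sup_n\|S_nf\|$ is bounded from $L^p(d\mu_\alpha;X)$ to $L^p(d\mu_\alpha)$.
\end{enumerate}
When they hold, $S_nf\to f$ almost everywhere for every $f\in L^p(d\mu_\alpha;X)$.
\end{corollary}

The case $\alpha=-1/2$ is the answer to Rubio de Francia's question.

\begin{remark}
We sort local Fourier coefficients by size and remove an exceptional set for each size, as in Carleson's original proof~\cite{Car}. We replace the Hilbert transform by Petermichl's dyadic shift~\cite{Pet}. Another proof of the scalar theorem based on BMO methods was given recently by Fragkos and Krause~\cite{FK}.

The new ingredient is Lemma~\ref{cover}, a substitute for Bessel's inequality that needs only martingale cotype. It exploits the fact that a large set of frequencies contains many lacunary configurations. An idea of this type appears, at a single scale, in Bourgain's Hausdorff-Young theorem~\cite{Bou82}. Our bound is weaker than the power bounds of~\cite{HL,AU}, and we make no claim about variational estimates. It suffices here because it is played against exponential tails.
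\end{remark}

\section{Auxiliary results}

In this section and the next, $X$ is a UMD space. For a bounded half-open interval $Q$, let $\cD(Q)$ be the family of intervals obtained from $Q$ by repeated bisection. We regard it as part of a dyadic grid on $\R$, so that every interval has a parent. A family $\cG\subset\cD(Q)$ is a \emph{tree} in $Q$ if $J\in\cG$, $J'\in\cD(Q)$ and $J\subset J'$ imply $J'\in\cG$. The left and right halves of $J$ are $J_-$ and $J_+$, and we put
\[
 h_J=\chi_{J_+}-\chi_{J_-},\qquad \varphi_J=h_{J_+}-h_{J_-}.
\]
Thus $\varphi_J$ equals $1$ on the outer quarters of $J$ and $-1$ on the inner ones.

We use two standard properties of $X$. First, there is $\beta$ such that, for all finite sums with $b_J\in X$ and all signs $\epsilon_J$,
\begin{equation}\label{umd}
 \Big\|\sum\epsilon_Jb_Jh_J\Big\|_{L^2(X)}\le\beta\Big\|\sum b_Jh_J\Big\|_{L^2(X)}.
\end{equation}
Second, $X$ has finite martingale cotype (see~\cite{Pis,HNVW}). This means that there is $q\in[2,\infty)$ such that every finite $X$-valued martingale difference sequence $(d_n)$ satisfies
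\begin{equation}\label{cotype}
 \sum_n\|d_n\|_{L^q(X)}^q\le C\Big\|\sum_nd_n\Big\|_{L^q(X)}^q .
\end{equation}

For $P\in\cP$ define the seminorm $|P|_J=\sup_JP-\inf_JP$. The following properties hold with constants depending only on $\delta$.
\begin{enumerate}
\item[(P1)] If $J\subset I$, then $|P|_J\le|P|_I$ and $|P|_J\le C\frac{|J|}{|I|}|P|_I$. If $I$ is the parent of $J$, then $|P|_I\le K_0|P|_J$, for a constant $K_0\ge1$.
\item[(P2)] For $\rho\ge1$, a subset of $\cP$ of $|\cdot|_J$-diameter at most $\rho D$ can be split into at most $(C\rho)^\delta$ sets of diameter at most $D$.
\item[(P3)] $|\av{e^{iP}}_J|\le C|P|_J^{-1/\delta}$.
\end{enumerate}
The first two follow by rescaling, since $\cP$ modulo constants has dimension $\delta$. The third is van der Corput's estimate~\cite[Proposition 2.1]{SW}.

We begin with a form of the John-Nirenberg lemma. For $J\in\cD(Q)$ let $\xi_J$ be a Banach space valued function that vanishes outside $J$ and is constant on each quarter of $J$. For $x\in I\in\cD(Q)$ put
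\[
 Z_I(x)=\sup_{x\in L\in\cD(I)}\Big\|\sum_{L\subset J\subset I}\xi_J(x)\Big\| .
\]
Let $K\subsetneq I$ be dyadic, with parent $K'$ and grandparent $K''$. If $J\supsetneq K''$, then $\xi_J$ is constant on $K'$. Hence
\begin{equation}\label{split}
 Z_I(x)\le Z_I(x')+\|\xi_{K'}\|_\infty+\|\xi_{K''}\|_\infty+Z_K(x),\qquad x\in K,\ x'\in K',
\end{equation}
where the term with $K''$ is absent if $K'=I$.

\begin{lemma}\label{JN}
If $\|\xi_I\|_\infty\le b$ and $\av{Z_I}_I\le b$ for all $I\in\cD(Q)$, then $|\{x\in Q:Z_Q(x)>tb\}|\le2^{1-t/4}|Q|$ for $t\ge0$.
\end{lemma}

\begin{proof}
The set $\{x\in I:Z_I(x)>2b\}$ is a union of dyadic intervals and has measure at most $|I|/2$. On each maximal one $K$, \eqref{split} gives $Z_I\le4b+Z_K$. So $F(t)=\sup_I|\{x\in I:Z_I(x)>tb\}|/|I|$ satisfies $F(t+4)\le F(t)/2$. Since $F\le1$, the lemma follows.
\end{proof}

\begin{lemma}\label{tree}
Let $\cG$ be a finite tree in $Q$ and $g\in L^1(Q;X)$, with $\|\av g_{J_\pm}\|\le\lambda$ for all $J\in\cG$. Put $b_J=\frac12(\av g_{J_+}-\av g_{J_-})$. Then
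\[
 \Big|\Big\{x\in Q:\sup_{x\in L\in\cD(Q)}\Big\|\sum_{J\in\cG,\ J\supset L}b_J\varphi_J(x)\Big\|>t\lambda\Big\}\Big|\le Ce^{-ct}|Q| .
\]
\end{lemma}

\begin{proof}
Fix $I\in\cG$, and let all sums run over $\cG\cap\cD(I)$. The sum $\sum b_Jh_J(x)$ telescopes to $\av g_{J(x)}-\av g_I$, where $J(x)$ is a half of a member of $\cG$. Its norm is therefore at most $2\lambda$.

Let $\epsilon_J$ be independent random signs. For each $x$, the families $(\epsilon_J\varphi_J(x))$ and $(\epsilon_Jh_J(x))$ have the same distribution. Using~\eqref{umd} twice,
\[
 \Big\|\sum b_J\varphi_J\Big\|_2^2
 \le\beta^2\,\mathbb E\Big\|\sum\epsilon_Jb_J\varphi_J\Big\|_2^2
 =\beta^2\,\mathbb E\Big\|\sum\epsilon_Jb_Jh_J\Big\|_2^2
 \le4\beta^4\lambda^2|I| .
\]
The partial sums of $\sum b_J\varphi_J$, taken by generations, form a martingale. By Doob's inequality, Lemma~\ref{JN} applies with $b=4\beta^2\lambda$ to the functions $\xi_J=b_J\varphi_J$ for $J\in\cG$ and $\xi_J=0$ otherwise.
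\end{proof}

Given $f\in L^1(Q;X)$, its local coefficients are
\[
 A_P(J)=\av{e^{iP}f}_J,\qquad J\in\cD(Q),\ P\in\cP .
\]
For a family $\cT$ of pairs $\tau=(I_\tau,P_\tau)\in\cD(Q)\times\cP$, write $m(\cT)=\sum_\tau|I_\tau|$. The next lemma says that all the large coefficients come from a small family of pairs.

\begin{lemma}\label{cover}
There are constants $C_0,C\ge1$ with the following property. Let $\|f\|\le1$ on $Q$, let $k\ge0$ be an integer, and put $D_k=C_02^{\delta k}$. Then there is a countable family $\cT$ with
\[
 m(\cT)\le e^{Ck^3}|Q|
\]
such that, whenever $\|A_P(J)\|>2^{-k}$, some $\tau\in\cT$ satisfies $J\subset I_\tau$ and $|P-P_\tau|_J\le2D_k$.
\end{lemma}

The proof is a double count. In a large set of frequencies, most members have neighbours at many different scales. Each such scale forces the martingale $J\mapsto A_P(J)$ to oscillate by about $2^{-k}$. Away from the family already built for $k-1$, this martingale is itself of size about $2^{-k}$, so by~\eqref{cotype} it cannot oscillate often.

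\begin{proof}
We may assume $|Q|=1$. We use induction on $k$, the empty family serving for $k=0$. Let $k\ge1$ and let $\cT'$ be the family for $k-1$. Put
\[
 \lambda=2^{-k},\qquad D=D_k,\qquad d=C_1k,
\]
where $C_0$ and the integer $C_1$ are fixed in Step~2. No constant below depends on $k$ or $f$.

\medskip\noindent\emph{Step 1: separated families.}
Call $\cT$ \emph{separated} if $\|A_{P_\tau}(I_\tau)\|>\lambda$ for all $\tau\in\cT$, and
\[
 |P_\tau-P_\sigma|_{I_\tau}>2D\qquad\text{whenever }\tau\neq\sigma\text{ and }I_\tau\subset I_\sigma .
\]
We shall prove that every finite separated family satisfies
\begin{equation}\label{rec}
 m(\cT)\le e^{Ck^2}\big(1+m(\cT')\big).
\end{equation}
This is enough. Indeed, run through $\cD(Q)$ in order of nonincreasing length, and at each $J$ add pairs $(J,P)$ for as long as the family stays separated. By~\eqref{rec}, only finitely many pairs are added at each $J$. The resulting family has the required covering property and satisfies~\eqref{rec}. Iterating~\eqref{rec} gives the bound $e^{Ck^3}$.

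\medskip\noindent\emph{Step 2: oscillating pairs.}
For a function $g$ on $J$, let $E_Jg$ be obtained by averaging $g$ over each dyadic subinterval of length $2^{-d}|J|$. Put
\[
 \Delta_{J,P}=\big(E_J(e^{iP}f)-A_P(J)\big)\chi_J,
\]
and call $(J,P)$ \emph{oscillating} if $\av{\|\Delta_{J,P}\|}_J\ge\lambda/4$. We claim that
\begin{equation}\label{osc}
 D<|P-\tilde P|_J\le K_0D\ \text{ and }\ \|A_{\tilde P}(J)\|\ge\lambda/2
 \quad\Longrightarrow\quad (J,P)\text{ is oscillating.}
\end{equation}
To see this, let $\eta=e^{i(\tilde P-P)}$. Then
\[
 A_{\tilde P}(J)=\av{(\eta-E_J\eta)e^{iP}f}_J+\av\eta_J\,A_P(J)+\av{\eta\,\Delta_{J,P}}_J .
\]
By (P3), the second term has norm at most $CD^{-1/\delta}$, which is at most $\lambda/8$ if $C_0$ is large. By (P1), the first has norm at most $C2^{-d}K_0D$, which is at most $\lambda/8$ if $C_1$ is then chosen large. This proves~\eqref{osc}.

\medskip\noindent\emph{Step 3: oscillating pairs are few.}
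Form a family $\cB$ by replacing each interval in $\cT'$ by its ancestor $d$ generations up, or by $Q$ if that ancestor is not contained in $Q$. Then $m(\cB)\le2^dm(\cT')$. Put $R=2DK_0^d$. Call $(J,P)$ \emph{free} if there is no $b\in\cB$ with
\[
 J\subset I_b\qquad\text{and}\qquad|P-P_b|_J\le R .
\]
For fixed $P$, the intervals $J$ with $(J,P)$ free form a tree in $Q$. By (P1) and the covering property of $\cT'$,
\begin{equation}\label{free}
 (J,P)\text{ free},\quad J'\in\cD(J),\quad|J'|\ge2^{-d}|J|
 \quad\Longrightarrow\quad\|A_P(J')\|\le2\lambda .
\end{equation}
We claim that, for all $I\in\cD(Q)$ and $P\in\cP$,
\begin{equation}\label{pack}
 \sum_{\substack{J\in\cD(I)\\(J,P)\text{ oscillating}}}|J|\le Cd\lambda^{-q}|I|,
 \qquad\qquad
 \sum_{\substack{J\in\cD(I)\\(J,P)\text{ free and oscillating}}}|J|\le Cd\,|I| .
\end{equation}
Split $\cD(I)$ into $d$ classes according to the generation modulo $d$. Within one class, the functions $\Delta_{J,P}$, grouped by generation, are martingale differences. Their sum over the first $n$ generations of the class telescopes to a difference of two coefficients, so its norm is at most $2$. If we sum only over the free pairs, the sum still telescopes, since these form a tree. By~\eqref{free}, its norm is then at most $4\lambda$. An oscillating pair has $\int\|\Delta_{J,P}\|^q\ge(\lambda/4)^q|J|$, so~\eqref{cotype} gives both estimates in~\eqref{pack}.

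Now fix a finite separated family $\cT$. For $\tau\in\cT$ and $b\in\cB$ define
\begin{align*}
 n_\tau(x)&=\#\{J:\ x\in J\subset I_\tau,\ (J,P_\tau)\text{ free and oscillating}\},\\
 n_b(x)&=\#\{J:\ x\in J\subset I_b,\ (J,P_b)\text{ oscillating}\}.
\end{align*}
By the second estimate in~\eqref{pack} and Lemma~\ref{JN}, there is an integer $\nu\le Ck^2$ such that
\begin{equation}\label{tail}
 |\{x\in I_\tau:n_\tau(x)>\nu\}|\le\tfrac\lambda4|I_\tau|,\qquad\tau\in\cT .
\end{equation}
By the first estimate,
\begin{equation}\label{big}
 \sum_{b\in\cB}\int_{I_b}(1+n_b)\le e^{Ck}m(\cT').
\end{equation}

\medskip\noindent\emph{Step 4: visible pairs.}
Say that $\tau\in\cT$ is \emph{visible} at $x\in I_\tau$ if $\|A_{P_\tau}(J)\|\ge\lambda/2$ for every dyadic $J$ with $x\in J\subset I_\tau$. The points of $I_\tau$ where $\tau$ is not visible form a disjoint union of dyadic intervals with coefficient of norm less than $\lambda/2$. Since $\|f\|\le1$,
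\[
 \lambda|I_\tau|<\Big\|\int_{I_\tau}e^{iP_\tau}f\Big\|
 \le\tfrac\lambda2|I_\tau|+|\{x\in I_\tau:\tau\text{ is visible at }x\}| .
\]
Let $V(x)$ be the set of those $\tau$ that are visible at $x$ and satisfy $n_\tau(x)\le\nu$. The last inequality and~\eqref{tail} give
\begin{equation}\label{lower}
 \int_Q\#V(x)\,dx\ge\tfrac\lambda4\,m(\cT).
\end{equation}

\medskip\noindent\emph{Step 5: sets with few scales are small.}
Fix $x\in Q$. If $P-\tilde P$ is not constant, let $J(P,\tilde P)$ be the smallest dyadic interval $J\ni x$ with $|P-\tilde P|_J>D$. It exists by (P1), and on it $|P-\tilde P|_J\le K_0D$. By~\eqref{osc},
\begin{equation}\label{see}
 \sigma\in V(x)\ \text{ and }\ J(P,P_\sigma)\subset I_\sigma
 \quad\Longrightarrow\quad\big(J(P,P_\sigma),P\big)\text{ is oscillating.}
\end{equation}
For distinct $\tau,\sigma\in V(x)$ write $J(\tau,\sigma)=J(P_\tau,P_\sigma)$. By separation, $J(\tau,\sigma)\subset I_\tau\cap I_\sigma$.

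We claim that there is a constant $K_1$ with the following property.
\begin{quote}
$(*)$ Let $S\subset V(x)$. If, for each $\tau\in S$, there are at most $n$ distinct intervals among the $J(\tau,\sigma)$, $\sigma\in S\setminus\{\tau\}$, then $\#S\le K_1^n$.
\end{quote}
This is clear if $\#S\le1$, and in particular if $n=0$. Otherwise, let $J=J(\tau_1,\tau_2)$ be the smallest of the intervals associated with pairs in $S$. The polynomials of $S$ have $|\cdot|_J$-diameter at most $K_0D$. By (P1), we may fix an ancestor $J^+$ of $J$, a bounded number of generations up, such that $|\cdot|_{J^+}\ge2|\cdot|_J$.

Every $\tau\in S$ has $|P_\tau-P_{\tau_i}|_J>D/2$ for $i=1$ or $i=2$, and hence $J(\tau,\tau_i)\subset J^+$ for that $i$. By (P1) and (P2), $S$ splits into at most $K_1$ parts of $|\cdot|_{J^+}$-diameter at most $D$. For $\tau,\sigma$ in the same part, $J(\tau,\sigma)\supsetneq J^+$. So each part satisfies the hypothesis of $(*)$ with $n-1$ in place of $n$, and $(*)$ follows by induction.

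\medskip\noindent\emph{Step 6: the size of $V(x)$.}
We prove that
\begin{equation}\label{upper}
 \#V(x)\le K_1^\nu\,e^{Ck}\Big(1+\sum_{b\in\cB:\ x\in I_b}\big(1+n_b(x)\big)\Big).
\end{equation}
Suppose first that $x$ lies in no $I_b$. Then every pair whose interval contains $x$ is free. By~\eqref{see}, every interval $J(\tau,\sigma)$ is counted in $n_\tau(x)$, and $(*)$ gives $\#V(x)\le K_1^\nu$.

Suppose now that $x$ lies in some $I_b$. For $\tau\in V(x)$, let $L_\tau$ be the largest $J\in\cD(Q)$ containing $x$ such that $(J,P_\tau)$ is not free. It exists by (P1). Choose $b(\tau)\in\cB$ with
\[
 L_\tau\subset I_{b(\tau)},\qquad|P_\tau-P_{b(\tau)}|_{L_\tau}\le R,
\]
and group the elements of $V(x)$ according to the pair $(b,L)=(b(\tau),L_\tau)$.

Each group has $|\cdot|_L$-diameter at most $2R$. By (P2) it splits into at most $(CR/D)^\delta\le e^{Ck}$ parts of diameter at most $D$. For distinct $\tau,\sigma$ in the same part we have $L\subsetneq J(\tau,\sigma)\subset I_\tau\cap I_\sigma$. So $(J(\tau,\sigma),P_\tau)$ is free by the choice of $L_\tau$, and oscillating by~\eqref{see}. It is therefore counted in $n_\tau(x)$. By $(*)$, each part has at most $K_1^\nu$ elements.

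It remains to count the intervals $L$ that occur with a given $b$. One possibility is $L=I_b$. Also, by separation, at most one $\tau\in V(x)$ satisfies $|P_\tau-P_b|_{I_\tau}\le D$, and this accounts for at most one more interval. In every other case $L\subsetneq I_b$, and $J^*=J(P_b,P_\tau)$ is contained in $I_\tau$. The parent $L'$ of $L$ is contained in $I_b$ and $(L',P_\tau)$ is free, so $|P_\tau-P_b|_{L'}>R>D$. Hence $J^*\subset L'\subset I_b$, and by~\eqref{see} $J^*$ is counted in $n_b(x)$. Since $|P_\tau-P_b|_L\le R$, (P1) gives
\[
 \tfrac12|J^*|\le|L|\le C(R/D)|J^*| .
\]
Thus each $J^*$ corresponds to at most $Cd$ intervals $L$. In all, at most $2+Cd\,n_b(x)$ intervals occur with $b$, which proves~\eqref{upper}.

Finally, integrate~\eqref{upper} and use~\eqref{big}, \eqref{lower} and $\nu\le Ck^2$. This gives~\eqref{rec}.
\end{proof}

\section{Proof of Theorem~\ref{t1}}

We first treat a dyadic operator, in which the integral defining $\cC$ is replaced by a sum of the terms
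\[
 b_P(J)\varphi_J(x),\qquad b_P(J)=\tfrac12\big(A_P(J_+)-A_P(J_-)\big)=\av{h_Je^{iP}f}_J .
\]

\subsection{The local estimate}

\begin{lemma}\label{local}
Let $r>1$, and let $\cG$ be a finite tree in $Q$ such that $\av{\|f\|^r}_J\le1$ for all $J\in\cG$. Then
\[
 Y(x)=\sup_{P\in\cP}\ \sup_{x\in L\in\cG}\Big\|\sum_{L\subset J\subset Q}b_P(J)\varphi_J(x)\Big\|
\]
satisfies $|\{x\in Q:Y(x)>t\}|\le Ce^{-ct}|Q|$ for all $t>0$.
\end{lemma}

\begin{proof}
Put $a_P(J)=\max_\pm\|A_P(J_\pm)\|$ and $\lambda_k=2^{1-k}$. For $J\in\cG$ we have $\av{\|f\|^r}_{J_\pm}\le2$, so $\av{\|f\|}_{J_\pm}\le2$ and $a_P(J)\le\lambda_0$.

We first find families $\cT_k$ and numbers $1\le R_k\le e^{Ck}$, with $m(\cT_k)\le e^{Ck^3}|Q|$, such that
\begin{equation}\label{levels}
 J\in\cG,\ a_P(J)>\lambda_k\quad\Longrightarrow\quad
 J\subset I_\tau\text{ and }|P-P_\tau|_J\le R_k\text{ for some }\tau\in\cT_k .
\end{equation}
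Take $\cT_0=\emptyset$ and $R_0=1$. For $k\ge1$, define $N_k$ by $2N_k^{1-r}=\lambda_k/2$, and let $f_k=f\chi_{\{\|f\|\le N_k\}}$. For $J\in\cG$ we have $\av{\|f-f_k\|}_{J_\pm}\le\lambda_k/2$. So if $a_P(J)>\lambda_k$, the function $f_k/N_k$ has a coefficient of norm greater than $\lambda_k/(2N_k)\ge2^{-Ck}$ on one half of $J$. Apply Lemma~\ref{cover} to $f_k/N_k$, and replace each interval other than $Q$ in the resulting family by its parent. By (P1), this gives~\eqref{levels}.

Next we define the exceptional set. For $k\ge1$ and $\tau\in\cT_k$, let $\cG_\tau$ consist of those $J\in\cG\cap\cD(I_\tau)$ for which no $\sigma\in\cT_{k-1}$ satisfies both $J\subset I_\sigma$ and $|P_\tau-P_\sigma|_J\le R_{k-1}$. This is a tree in $I_\tau$, and $a_{P_\tau}(J)\le\lambda_{k-1}$ on it by~\eqref{levels}. For $x\in I_\tau$ put
\[
 Y_\tau(x)=\sup_{x\in L\in\cD(I_\tau)}\Big\|\sum_{J\in\cG_\tau,\ J\supset L}b_{P_\tau}(J)\varphi_J(x)\Big\| .
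\]
Let $t\ge1$, and let $E$ be the union, over $k\ge1$ and $\tau\in\cT_k$, of the sets where $Y_\tau>(C_2k^3+kt)\lambda_k$. If $C_2$ is large enough, Lemma~\ref{tree} gives
\[
 |E|\le C\sum_{k\ge1}e^{-c(C_2k^3+kt)}\,m(\cT_k)\le Ce^{-ct}|Q| .
\]
It suffices to prove that $Y\le Ct$ outside $E$.

Fix $x\notin E$, $P\in\cP$ and $L\in\cG$ with $x\in L$. For $L\subset J\subset Q$, define the \emph{level} of $J$ as the least $k$ for which some $\tau\in\cT_k$ satisfies
\[
 J\subset I_\tau\qquad\text{and}\qquad|P-P_\tau|_J\le R_k+1 .
\]
If there is no such $k$, then $b_P(J)=0$ by~\eqref{levels}. Otherwise $k\ge1$ and $a_P(J)\le\lambda_{k-1}$. The level cannot increase when $J$ shrinks, so the intervals of a given level $k$ are consecutive. Choose $\tau\in\cT_k$ as above for the largest of them.

By (P1), all the intervals of level $k$, except the $Ck$ largest ones, satisfy $|P-P_\tau|_J\le\lambda_k\le1$. Those largest ones contribute at most $Ck\lambda_k$ to the sum defining $Y(x)$. The remaining ones belong to $\cG_\tau$, since otherwise their level would be at most $k-1$. For them,
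\[
 \big\|b_P(J)-e^{i(P-P_\tau)(x)}\,b_{P_\tau}(J)\big\|\le2|P-P_\tau|_J,
\]
and by (P1) these errors add up to at most $C\lambda_k$. The sum of $b_{P_\tau}(J)\varphi_J(x)$ over consecutive members of $\cG_\tau$ has norm at most $2Y_\tau(x)$. Adding over all levels,
\[
 \Big\|\sum_{L\subset J\subset Q}b_P(J)\varphi_J(x)\Big\|\le C\sum_{k\ge1}(k^3+kt)\lambda_k\le Ct .\qedhere
\]
\end{proof}

\subsection{The weighted estimate}

Choose $1<r<p$ with $w\in A_{p/r}$. Then $\cM_rf=(\cM\|f\|^r)^{1/r}$ satisfies
\begin{equation}\label{Mr}
 \|\cM_rf\|_{L^p(w)}\le C\|f\|_{L^p(w;X)}.
\end{equation}
Fix an interval $Q_0$ and a number $\ell>0$. For $x\in Q\in\cD(Q_0)$ put
\[
 T_Qf(x)=\sup_{P\in\cP}\ \sup_{\substack{x\in L\in\cD(Q)\\|L|\ge\ell}}
 \Big\|\sum_{L\subset J\subset Q}b_P(J)\varphi_J(x)\Big\| .
\]
This is a bounded step function. We show that
\begin{equation}\label{dyadic}
 \int_{Q_0}(T_{Q_0}f)^pw\le C\int_{Q_0}(\cM_rf)^pw,
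\end{equation}
with $C$ independent of $Q_0$ and $\ell$, by the usual good-$\lambda$ argument~\cite{CF}.

Let $t>0$ and $0<\gamma\le1/4$, and let $Q$ be a maximal dyadic interval in $\{T_{Q_0}f>t\}$. Since $\|b_P(J)\|\le\av{\|f\|}_J$, \eqref{split} gives
\[
 T_{Q_0}f\le t+2\cM_rf+T_Qf\qquad\text{on }Q.
\]
(This is trivial if $Q=Q_0$.) The intervals $J\in\cD(Q)$ with $|J|\ge\ell$ that meet $\{\cM_rf\le\gamma t\}$ form a finite tree, on which $\av{\|f\|^r}_J\le(\gamma t)^r$. Lemma~\ref{local}, applied to $f/(\gamma t)$, yields
\[
 |\{x\in Q:T_{Q_0}f>2t,\ \cM_rf\le\gamma t\}|\le Ce^{-c/\gamma}|Q| .
\]
An $A_p$ weight satisfies $w(E)\le C(|E|/|Q|)^cw(Q)$ for $E\subset Q$. Summing over $Q$, we obtain on $Q_0$
\[
 w\{T_{Q_0}f>2t\}\le Ce^{-c/\gamma}\,w\{T_{Q_0}f>t\}+w\{\cM_rf>\gamma t\}.
\]
Integrating against $t^{p-1}\,dt$ and taking $\gamma$ small proves~\eqref{dyadic}.

\subsection{The Hilbert kernel}

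We now average over grids, following~\cite{Pet}. Let $h$ and $\varphi$ be the functions $h_J$ and $\varphi_J$ for $J=[0,1)$, and put
\[
 \psi(z)=\int\varphi(y+z)h(y)\,dy,\qquad\psi_\rho(z)=\rho^{-1}\psi(z/\rho).
\]
The function $\psi$ is odd, bounded and supported in $[-1,1]$, and
\[
 \int_0^1\psi=-\int_0^1\varphi(x)\min\{x,1-x\}\,dx=\frac18 .
\]
Hence $8\int_\varepsilon^\infty\psi_\rho(z)\,d\rho/\rho$ equals $1/z$ for $|z|>\varepsilon$, and is $O(1/\varepsilon)$ for $|z|\le\varepsilon$. Since $\int\|f(y)\|(1+|y|)^{-1}dy<\infty$ for $f\in L^p(w;X)$, it follows that
\begin{equation}\label{smooth}
 \cC f(x)\le C\cM_rf(x)+8\liminf_{n\to\infty}F_n(x),
\end{equation}
where
\[
 F_n(x)=\sup_{P\in\cP}\ \sup_{2^{-n}\le\varepsilon\le2^n}
 \Big\|\int_\varepsilon^{2^{n+1}}\psi_\rho*(e^{iP}f)(x)\,\frac{d\rho}\rho\Big\| .
\]

For $\sigma\in[1,2)$ and $a\in[0,\sigma2^n)$, tile $\R$ by the intervals $Q_0=a+\sigma2^n[j,j+1)$, $j\in\Z$. Let $T^{\sigma,a}f$ be the function equal to $T_{Q_0}f$ on each of them, with $\ell=2^{-n}$. Let $\rho=\sigma2^i$ with $i\le n$. The mean with respect to $a$ of $\sum_{|J|=\rho}b_P(J)\varphi_J(x)$ is exactly $\psi_\rho*(e^{iP}f)(x)$. Therefore
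\[
 F_n(x)\le\int_1^2\frac1{\sigma2^n}\int_0^{\sigma2^n}T^{\sigma,a}f(x)\,da\,\frac{d\sigma}\sigma .
\]
By Minkowski's inequality and~\eqref{dyadic}, $\|F_n\|_{L^p(w)}\le C\|\cM_rf\|_{L^p(w)}$ uniformly in $n$. Theorem~\ref{t1} now follows from~\eqref{smooth}, Fatou's lemma and~\eqref{Mr}.\qed

\section{Proof of Theorem~\ref{t2}}

Put $s_0=0$, $M_n=(s_n+s_{n+1})/2$ and $g(y)=|y|^\kappa f(y)$. The norm of $f$ in $L^p(U^pd\mu_\alpha;X)$ is a constant multiple of the norm of $g$ in $L^p(w;X)$. From the definition of $e_j$,
\[
 |x|^\kappa S_nf(x)=\int_{-1}^1K_n(x,y)g(y)\,dy,\qquad
 K_n(x,y)=(\alpha+1)|xy|^\kappa+\sum_{j=1}^n\frac{G(s_j)}{s_jJ_\alpha(s_j)^2},
\]
where $G(z)=u(zx)u(zy)+v(zx)v(zy)$.

We estimate $K_n$ by the contour method of~\cite[Lemma 1]{CPRV}. The denominator $2-x-y$ printed there has to be replaced by $2-|x|-|y|$, as the periodic case $\alpha=-1/2$ shows when $x\to1$ and $y\to-1$. This is why our hypothesis concerns periodic extensions, and why we include a proof.

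\begin{lemma}\label{kernel}
Let $a_n(x)=\frac12|W(M_nx)|^2$ if $M_n|x|\ge1$, and $a_n(x)=0$ otherwise. These functions are uniformly bounded, and for nonzero $x,y\in(-1,1)$ with $x\neq y$,
\begin{equation}\label{kerest}
 \Big|K_n(x,y)-a_n(x)\frac{\sin M_n(x-y)}{x-y}\Big|
 \le C\Big(\frac{|x/y|^\theta+|y/x|^\theta}{|x|+|y|}+\frac1{2-|x|-|y|}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The function $G$ extends holomorphically to $\Real z>0$. The standard bounds for Bessel functions give
\begin{equation}\label{G}
 |G(z)|\le C(1+|zx|^{-\theta})(1+|zy|^{-\theta})\,e^{(|x|+|y|)|\Imag z|}.
\end{equation}
Let $Y_{\alpha+1}$ be the Weber function and $H^{(1)}_{\alpha+1}$, $H^{(2)}_{\alpha+1}$ the Hankel functions. By the Wronskian formula, the residue of $GY_{\alpha+1}/J_{\alpha+1}$ at $s_j$ is $-2G(s_j)/(\pi s_jJ_\alpha(s_j)^2)$. Integrate this function around a tall rectangle with vertical sides on $\Real z=M_0$ and $\Real z=M_n$. Write
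\[
 \frac{Y_{\alpha+1}}{J_{\alpha+1}}=i-i\frac{H^{(1)}_{\alpha+1}}{J_{\alpha+1}}\quad(\Imag z>0),\qquad
 \frac{Y_{\alpha+1}}{J_{\alpha+1}}=-i+i\frac{H^{(2)}_{\alpha+1}}{J_{\alpha+1}}\quad(\Imag z<0).
\]
By Cauchy's theorem, the terms $\pm i$ contribute $-2i\int_{M_0}^{M_n}G$. By Hankel's asymptotic formulas, the two quotients of Hankel and Bessel functions are $O(e^{-2|\Imag z|})$ on the corresponding parts of the contour, uniformly in $n$. Let the height of the rectangle tend to infinity, and use~\eqref{G} both on the contour and on $(0,M_0)$. We obtain
\[
 K_n(x,y)=\frac12\int_0^{M_n}G(z)\,dz+O\Big(\frac{|xy|^{-\theta}}{2-|x|-|y|}\Big).
\]
Since $2\theta<1$, the error is bounded by the right hand side of~\eqref{kerest}.

The recurrence formulas for Bessel functions give $W'=iW+(\kappa/t)\overline W$. Differentiating in $M$, we find
\[
 \frac12\int_0^MG(z)\,dz=\frac{\Imag\big(W(Mx)\overline{W(My)}\big)}{2(x-y)}
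 =\frac{v(Mx)u(My)-u(Mx)v(My)}{2(x-y)} .
\]
We estimate this for $M=M_n$ using $|u(t)|\le C(1+|t|^{-\theta})$ and $|v(t)|\le C\min\{1,|t|^\theta\}$. These bounds also show that the $a_n$ are uniformly bounded.

If $|x-y|>|x|/2$, then $|x-y|\ge c(|x|+|y|)$, and the numerator is $O(|x/y|^\theta+|y/x|^\theta)$. The term with $a_n$ obeys the same bound.

If $|x-y|\le|x|/2$ and $M|x|<1$, then~\eqref{G} gives $\int_0^M|G|\le CM(M|x|)^{-2\theta}\le C/|x|$.

Finally, let $|x-y|\le|x|/2$ and $M|x|\ge1$. The derivative of $e^{-it}W(t)$ is $O(1/|t|)$ for $|t|\ge1/2$, so
\[
 W(Mx)\overline{W(My)}=e^{iM(x-y)}|W(Mx)|^2+O(|x-y|/|x|).
\]
In all three cases~\eqref{kerest} follows.
\end{proof}

\subsection{The maximal inequality}

Extend $g$ by zero and $w$ periodically. Being the geometric mean of the weights in~\eqref{cond}, $w$ belongs to $A_p$. By Lemma~\ref{kernel},
\[
 |x|^\kappa\sup_n\|S_nf(x)\|\le C\,\cC g(x)
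 +C\int_{-1}^1\Big(\frac{|x/y|^\theta+|y/x|^\theta}{|x|+|y|}+\frac1{2-|x|-|y|}\Big)\|g(y)\|\,dy .
\]
Theorem~\ref{t1} with $\delta=1$ controls the first term in $L^p(w)$.

The kernel $1/(|x|+|y|)$ is dominated by the sum of the Hardy kernel $|x|^{-1}\chi_{\{|y|\le|x|\}}$ and its transpose. The Hardy operator is dominated by $\cM$, so by duality both are bounded on $L^p$ with any $A_p$ weight. Applying this to the two weights in~\eqref{cond} controls the terms containing $\theta$. If $(-1,0)$ is translated to $(1,2)$, then $1-|x|$ becomes the distance to the point $1$. The last kernel is thus of the same type, and it is bounded on $L^p(w)$ as well.

\subsection{Convergence}

By the maximal inequality, it is enough to prove convergence for the dense class $C_c^\infty((-1,1)\setminus\{0\})\otimes X$, and hence for scalar functions $f\in C_c^\infty((-1,1)\setminus\{0\})$. The Dunkl operator
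\[
 \Lambda f(x)=f'(x)+\kappa\,\frac{f(x)-f(-x)}x
\]
preserves this class, is skew-symmetric with respect to $\mu_\alpha$, and satisfies $\Lambda e_{\pm j}=\pm is_je_{\pm j}$. So the coefficients of $f$ decay faster than any power of $|j|$, whereas $\|e_j\|_\infty$ grows at most polynomially. The series therefore converges uniformly, and by completeness its sum is $f$. Since $U^pd\mu_\alpha$ is a finite measure, it also converges in norm.\qed

\section{Proof of Theorem~\ref{t3}}

Let $I=[1/3,2/3]$. On $I\times I$ the right hand side of~\eqref{kerest} is bounded, and $a_n\to1/\pi$ uniformly on $I$. The hypothesis thus implies that the operators
\[
 B_ng(x)=\int_I\frac{\sin M_n(x-y)}{x-y}\,g(y)\,dy
\]
are bounded on $L^p(I;X)$, uniformly for large $n$. Let $g$ be a smooth $X$-valued function supported in the interior of $I$. For $x\in I$,
\[
 e^{-iM_nx}B_n(e^{iM_n\cdot}g)(x)=\int_I\frac{1-e^{-2iM_n(x-y)}}{2i(x-y)}\,g(y)\,dy
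 \ \longrightarrow\ \frac1{2i}\,\mathrm{p.v.}\!\int_I\frac{g(y)}{x-y}\,dy+\frac\pi2\,g(x).
\]
By Fatou's lemma, the Hilbert transform is bounded on $L^p(I;X)$. It commutes with translations and dilations, so it is bounded on $L^p(\R;X)$. By Bourgain's theorem~\cite{Bou83}, $X$ is a UMD space.\qed

\end{document}
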